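\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kb}{\overline{k}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\univ}[1]{\mathcal{U}(\lie{#1})}
\newcommand{\Zg}{\mathcal{Z}(\lie{g})}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\kx}{k\langle x\rangle}
\DeclareMathOperator{\Ann}{Ann}
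\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\let\Re\relax \DeclareMathOperator{\Re}{Re}
\let\Im\relax \DeclareMathOperator{\Im}{Im}

\begin{document}

\title{Absolute continuity of branching laws\\ for arbitrary real algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the restriction of an irreducible unitary representation of a real linear algebraic group to an algebraic subgroup. Neither group is assumed to be reductive. We prove that singular continuous spectrum never occurs: the measure in the irreducible decomposition is absolutely continuous along countably many semialgebraic families of ideals of the enveloping algebra. The families are defined over the field of definition of the given data. The same holds for induced representations and tensor products.

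The work is motivated by the theorem of M.\ Kitagawa on the support of the $\Zg$-action for reductive $\lie{g}$. The proof rests on a class of unitary representations, defined by holonomic matrix coefficients, which is preserved by each step of the Mackey--Duflo reduction.
\end{abstract}

\section{Introduction}

This paper determines the type of the measure in the branching law for an arbitrary pair of real linear algebraic groups. Parabolic subgroups, Jacobi groups and the Poincar\'e group are typical of the subgroups that we have in mind.

Let $G$ be a real linear algebraic group with complexified Lie algebra $\lie{g}$. Since $G$ is of type I, a unitary representation $\rho$ of $G$ decomposes as
\begin{align}
\rho\simeq\int_{\widehat G}^{\oplus} m(\tau)\,\tau\,d\mu(\tau), \label{eqn:decomp}
\end{align}
and the class of $\mu$ is unique. Every finite Borel measure occurs for some $\rho$. We ask which ones can occur when $\rho$ is the restriction of an irreducible representation of a larger algebraic group.

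For reductive $G$, M.\ Kitagawa \cite{Ki} solved an algebraic version of this problem. He showed that the associated primes of the center $\Zg$ on an irreducible module of a larger algebra define translates of one rational subspace of the dual of a Cartan subalgebra. He regards these translates as a model for the largest components of the support of $\mu$, and interprets his ranks under the proviso that the support consists of algebraic sets. For non-reductive $G$ even the model is missing. The center may be trivial, and the spectrum may fill a curved variety.

We therefore replace the infinitesimal character of $\tau$ by the annihilator $\Ann(\tau)\subset\univ{g}$ of its smooth vectors. It determines $\tau$ up to finitely many possibilities (Theorem \ref{thm:irreducible}). We say that $\rho$ is \textit{tame} if it has a countable decomposition
\begin{align}
\rho\simeq\bigoplus_{j}\int_{\Sigma_j}^{\oplus} m_j(x)\,\tau_{j,x}\,dx \label{eqn:tame}
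\end{align}
with the following properties.
\begin{enumerate}
\item $\Sigma_j$ is a Borel subset of a cube $(0,1)^{d_j}$ ($d_j\geq0$), $dx$ is the Lebesgue measure, and the $\tau_{j,x}$ are irreducible and pairwise inequivalent.
\item There is an injective semialgebraic map $\varphi_j$ from $(0,1)^{d_j}$ to the Grassmannian of some $\mathcal{U}_{n}(\lie{g})$ such that, for $x\in\Sigma_j$, the subspace $\varphi_j(x)$ equals $\Ann(\tau_{j,x})\cap\mathcal{U}_n(\lie{g})$ and generates $\Ann(\tau_{j,x})$.
\end{enumerate}
The terms with $d_j=0$ form the discrete spectrum. Our main result is as follows. It is proved in Subsection \ref{sub:decomp}.

\begin{theorem}\label{intro:main}
Let $\widetilde G\supset G\supset G'$ be real linear algebraic groups. The following representations of $G$ are tame.
\begin{enumerate}
\item The restriction of any irreducible unitary representation of $\widetilde G$.
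\item The representation induced from any irreducible unitary representation of $G'$.
\item The tensor product of finitely many irreducible unitary representations.
\item The representation on $L^2(X)$ for any semialgebraic $G$-manifold $X$.
\end{enumerate}
Suppose that the groups and $X$ are defined over a countable real closed field $k\subset\RR$, and the annihilators of the given representations are defined over $\kb=k(\sqrt{-1})$. Then the maps $\varphi_j$ can be defined over $k$.
\end{theorem}

\begin{corollary}\label{intro:cor}
Let $\rho$ and $k$ be as in Theorem \ref{intro:main}.
\begin{enumerate}
\item No symmetric element of $\univ{g}^G$ has singular continuous spectrum in $\rho$.
\item The annihilator of every irreducible subrepresentation of $\rho$ is defined over $\kb$.
\end{enumerate}
\end{corollary}

For instance, if $G$ and $G'$ are defined over $\mathbb{Q}$, then the annihilator of every discrete series representation for $G/G'$ is defined over $\overline{\mathbb{Q}}$.

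We shall explain the method. Mackey's theory reduces the unitary dual of $G$ to those of the stabilizers of characters of an abelian normal subgroup, and finally to reductive groups. However, it does not reduce a branching problem to another branching problem. The representations of the stabilizers act on multiplicity spaces, which are not given as restrictions of irreducible representations. They also depend on continuous parameters. A result for each value of the parameter does not suffice, because an eigenvalue depending only measurably on the parameter could produce a singular measure.

To overcome the first difficulty, we enlarge the class of representations. A unitary representation is called \textit{holonomic} if the vectors $v$ whose matrix coefficients $\langle\rho(g)v,v\rangle$ satisfy holonomic systems span a dense subspace (Definition \ref{def:holrep}). Irregular singularities are allowed, since the reduction involves Fourier transforms. For the second difficulty, we keep track of the field over which the systems are defined. Passing to the stabilizer of a character enlarges this field only by the coordinates of the character (Lemma \ref{lem:stabilizer}). Theorem \ref{intro:main} is a special case of the following result. See Proposition \ref{prop:operations} and Theorems \ref{thm:irreducible} and \ref{thm:tame}.

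\begin{theorem}\label{intro:holonomic}
The class of holonomic representations of real linear algebraic groups contains all irreducible unitary representations, and is closed under restriction, induction and tensor product. Every holonomic representation is tame.
\end{theorem}

The induction starts from holonomic representations of reductive groups. For these, the infinitesimal character is distributed absolutely continuously on countably many affine subspaces with rational directions (Theorem \ref{thm:reductive}). This is the shape found algebraically in \cite{Ki}. Curved families come only from the unipotent steps.

Let us recall earlier work. For nilpotent and exponential groups, the decomposition \eqref{eqn:decomp} is given explicitly by the orbit method \cite{CG,Fu}. For the mirabolic subgroup of a general linear group, the restriction is irreducible \cite{Ba}. The unitary dual of a general algebraic group was described by M.\ Duflo \cite{Du82}, and our induction follows his use of Mackey's theory. For reductive pairs, the discrete case is the subject of the theory of T.\ Kobayashi \cite{Ko}; see \cite{Ki26} for a recent criterion. For homogeneous spaces of reductive groups, see \cite{DKKS} for the real spherical case and \cite{HaOs} for the asymptotic support.

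Several tools are adapted from other contexts. The operations on holonomic distributions go back to J.\ Bernstein \cite{Be}; close variants appear in \cite{Oa,GSS,ACRS}, and $D$-modules generated by matrix coefficients are studied in \cite{Li}. In the reductive step we combine the multipliers of J.\ Arthur \cite{Ar}, a group version of the system of Hotta--Kashiwara \cite{HoKa}, and contour shifts in the manner of Langlands and Heckman--Opdam \cite{HeOp}.

Theorem \ref{intro:main} describes the form of a branching law. It does not compute the sets $\Sigma_j$ or the multiplicities $m_j$. It fails for non-algebraic Lie groups (Example \ref{ex:Mautner}).

Section 2 collects known facts and compares annihilators under Mackey's reduction. In Section 3 we develop the theory of holonomic representations. Section 4 applies it to the branching problem.

\subsection*{Notation and convention}

Hilbert spaces are separable. The Lie algebra of a real group $G$ is written $\lie{g}_\RR$ and its complexification $\lie{g}$. Bold letters denote algebraic varieties, and $G_0$ is the identity component. For a vector $v$ in a unitary representation $\rho$, we put $c_v(g)=\langle\rho(g)v,v\rangle$. For a Borel set $\N\subset\widehat G$, we write $P_\N$ for the corresponding central projection and put $\mu_v(\N)=\|P_\N v\|^2$.

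The letter $k$ always denotes a countable real closed subfield of $\RR$. For $x\in\RR^d$, we write $\kx$ for the real closure of $k(x)$ in $\RR$. \textit{Definable} means semialgebraic over $k$; definable maps need not be continuous. There are countably many definable maps, and a point has coordinates in $\kx$ if and only if it is the value of one of them at $x$. See \cite{BCR} for semialgebraic geometry.

\section{Preliminary}

This section fixes the class of groups and states the known results that we use.

\subsection{Nash group}

Metaplectic coverings appear in the induction. We therefore work with the almost linear Nash groups of \cite{Su}. By a \textit{group over $k$} we mean a definable affine Nash group with a definable homomorphism to some $\mathrm{GL}_n(\RR)$ with finite kernel.

The class is closed under definable subgroups and quotients. Levi and Iwasawa decompositions are Nash, and compact groups have faithful Nash representations \cite{Su}. By the Tarski--Seidenberg principle, all these data can be chosen definable, and the $k$-points are dense. The groups are of type I \cite{Di,Du82}.

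We denote by $\widehat G(k)$ the set of $\tau\in\widehat G$ such that $\Ann(\tau)$ is defined over $\kb$. We shall use the following observation.
\begin{itemize}
\item[$(*)$] If a finite set of ideals of $\univ{g}$ is stable under $\mathrm{Aut}(\CC/\kb)$, then each member is defined over $\kb$.
\end{itemize}
If $G$ is connected, $\Ann(\tau)$ is prime, because an ideal acting non-trivially has dense range. In general, $\tau|_{G_0}$ is a finite sum of conjugate irreducible representations. Hence $\Ann(\tau)$ is the intersection of finitely many conjugate prime ideals.

\subsection{Holonomic module}

For a smooth affine variety $\mathbf X$ over $\kb$, let $\D(\mathbf X)$ be its algebra of differential operators. For an affine space or a torus, $\D_{\leq m}$ denotes the span of the products of at most $m$ standard generators.

\begin{fact}[see \cite{Be,HTT}]\label{fact:D}\leavevmode
\begin{enumerate}
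\item Holonomicity is preserved by subquotients, finite sums, tensor products, inverse and direct images, twists by exponentials of regular functions, and partial Fourier transforms. It is also preserved by Kashiwara's equivalence for closed embeddings.
\item On an affine space or a torus of dimension $n$, a cyclic module $\D u$ is holonomic if and only if $\dim\D_{\leq m}u=O(m^n)$.
\item If $M$ is holonomic on an affine space and $p\neq0$ is a polynomial, then $\kb(s)\otimes M[p^{-1}]p^s$ is holonomic over $\kb(s)$.
\item A holonomic module is an integrable connection outside a hypersurface.
\end{enumerate}
\end{fact}

A distribution $u$ is called \textit{holonomic} (over $k$) if $\D u$ is holonomic. Such distributions form a complex vector space stable under complex conjugation.

\subsection{Infinitesimal character}\label{sub:inf}

Let $G$ be a connected reductive group over $k$. Let $\bG$ be the Zariski closure of its image in $\mathrm{GL}_n$, and $K=G^\theta$ a maximal compact subgroup. Fix a maximally split $\theta$-stable Cartan subalgebra $\lie{h}_\RR$. Let $\bT\subset\bG$ be the corresponding torus and $W$ the Weyl group.

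Set $\lie{h}_c=\lie{h}_\RR^{-\theta}\oplus\sqrt{-1}\lie{h}_\RR^{\theta}$. Its real dual $E$ is spanned by the characters of $\bT$. Real parts and complex conjugates in $\lie{h}^*=E_\CC$ are taken with respect to $E$. For $\phi\in C_c^\infty(\lie{h}_c)$, we put $\widehat\phi(s)=\int\phi(t)e^{s(t)}dt$.

\begin{fact}\label{fact:inf}\leavevmode
\begin{enumerate}
\item Only finitely many elements of $\widehat G$, and finitely many primitive ideals, have a given infinitesimal character \cite{Kn,Du77}.
\item The infinitesimal character $\Lambda$ of $\tau\in\widehat G$ satisfies $\theta\overline\Lambda\in W\Lambda$. If $\tau$ contains a given $K$-type, then $\Re\Lambda$ lies in a bounded set depending only on that $K$-type.
\end{enumerate}
\end{fact}

The bound follows from \cite[Theorem 16.10]{Kn} and the Casimir inequality. See \cite[Subsection 4.3]{Ki}.

\begin{fact}[J.\ Arthur {\cite[Theorems III.4.1 and III.4.2]{Ar}}]\label{fact:Arthur}
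Let $\gamma\in C_c^\infty(\lie{h}_c)^W$, and let $\Gamma$ be a finite set of $K$-types. There is a $K$-finite $f_{\gamma,\Gamma}\in C_c^\infty(G)$ which acts by $\widehat\gamma(\Lambda)P_\Gamma$ on every minimal principal series. Here $\Lambda$ is the infinitesimal character and $P_\Gamma$ is the projection to the $K$-types in $\Gamma$. Moreover, a $K$-finite test function acting by zero on all minimal principal series is zero.
\end{fact}

To obtain this form, apply the multiplier theorem to an approximate identity. In the limit, $\widehat\gamma P_\Gamma$ satisfies the linear relations defining the Paley--Wiener space.

\subsection{Mackey's reduction}\label{sub:Mackey}

Let $G$ be a group over $k$ with unipotent radical $U\neq1$. Fix a definable abelian subgroup $A\subset U$, normal in $G$, of maximal dimension. We identify $\psi\in\lie{a}_\RR^*$ with the character $e^{\sqrt{-1}\psi}$ of $A$. Let $G_\psi$ be its stabilizer and $\lie{m}_\psi\subset\univ{a}$ the corresponding maximal ideal.

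A \textit{$\psi$-representation} is a unitary representation $\sigma$ of $G_\psi$ on which $A$ acts by $\psi$. We realize $\Ind\sigma$ on functions on $G$ with
\[
F(gh)=\delta(h)^{-1/2}\sigma(h)^{-1}F(g)\quad(h\in G_\psi),\qquad \delta(h)=|{\det}_{\lie{g}/\lie{g}_\psi}\Ad(h)|^{-1}.
\]
The $G$-orbits in $\lie{a}_\RR^*$ are locally closed, so Mackey's theory applies.

\begin{fact}[\cite{Ma}]\label{fact:Mackey}
Induction is an equivalence, compatible with direct integrals, from $\psi$-representations to unitary representations of $G$ whose $A$-spectrum is concentrated on $G\psi$. Every unitary representation of $G$ is a direct integral of such representations over the space of orbits.
\end{fact}

A $\psi$-representation factors through $G_\psi/\exp(\ker\psi)$. We call $\psi$ \textit{exceptional} if this group has dimension $\dim G$. This means that $\dim A=1$, $\psi\neq0$ and $G_\psi$ is open. Then $A$ is the center of $U$. Moreover, $U$ is at most two-step nilpotent, since otherwise the second last non-trivial term of its descending central series would be a larger abelian normal subgroup. Hence $U$ is a Heisenberg group or $U=A$. Write $G_\psi=R\ltimes U$ with $R$ reductive.

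\begin{fact}[see \cite{Du82,Fo}]\label{fact:Weil}
Suppose that $\psi$ is exceptional and $k$-rational. There are a double cover $\widetilde R$ of $R$ over $k$, a unitary representation $\omega$ of $\widetilde R\ltimes U$ which is irreducible on $U$, and a unit vector $e$ (the vacuum) with the following properties.
\begin{enumerate}
\item $\sigma_1\mapsto\sigma_1\otimes\omega$ is an equivalence from genuine unitary representations of $\widetilde R$ to $\psi$-representations.
\item $\univ{g}/\lie{m}_\psi\univ{g}\simeq\univ{r}\otimes\mathcal{W}$ over $\kb$, where $\mathcal{W}$ is a Weyl algebra. The annihilator of $\sigma_1\otimes\omega$ corresponds to $\Ann(\sigma_1)\otimes\mathcal{W}$.
\item $\langle\omega(ru)e,e\rangle=j(r)e^{q(r,u)}$, where $j$ and $q$ are definable, $j$ has no zero, $\Re q\leq0$ and $q(r,1)=0$.
\item The projection to $\CC e$ is a multiple of $\omega(\nu)$, where $\nu$ is a Gaussian measure with $k$-rational covariance on a complement of $\lie{a}_\RR$ in $\lie{u}_\RR$.
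\end{enumerate}
\end{fact}

The next lemma is in the spirit of the description of annihilators in \cite{Du82}. We include a proof because we need the fields of definition.

\begin{lemma}\label{lem:ann}
Let $\psi$ be $k$-rational and $\sigma$ an irreducible $\psi$-representation. Then $\Ann(\Ind\sigma)$ is defined over $\kb$ if and only if $\Ann(\sigma)$ is. Moreover, $\Ann(\Ind\sigma)$ determines $\Ann(\sigma)$ up to finitely many possibilities.
\end{lemma}

\begin{proof}
Set $I=\Ann(\Ind\sigma)$ and $J=\Ann(\sigma\otimes\delta^{1/2})$. By the Poincar\'e--Birkhoff--Witt theorem, $u\in\univ{g}$ satisfies $(uF)(1)=0$ for all smooth vectors $F$ if and only if $u\in J\univ{g}$. Hence
\begin{align}
I=\bigcap_{g}\Ad(g)(J\univ{g}). \label{eqn:ann}
\end{align}
Here $g$ may run over the $k$-points of $G$, and $\Ad(g)$ may equally run over the Zariski closure $\mathbf L$ of $\Ad(G)$. This proves the `if' part.

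Let $\mathbf S\subset\mathbf L$ be the stabilizer of $\psi$, and put $J'=\bigcap_{s\in\mathbf S}s(J)$. The intersection is finite, since $\mathbf S_0$ preserves every ideal of $\mathcal U(\lie g_\psi)$. We claim that
\[
I+\lie{m}_\psi\univ{g}=J'\univ{g}.
\]
The inclusion $\subset$ follows from \eqref{eqn:ann}. Under left multiplication by $\univ{a}$, the space $Q=\univ{g}/I$ is an equivariant quasi-coherent sheaf on the closure of the orbit $\mathbf L/\mathbf S$. The $\mathbf S$-submodule $J'\univ{g}/(I+\lie{m}_\psi\univ{g})$ of its fiber defines a subsheaf on the orbit. This subsheaf is the restriction of a submodule $Q'\subset Q$. A representative of an element of $Q'$ lies in $\Ad(g)(J\univ{g})$ for all $g$. Thus $Q'=0$ by \eqref{eqn:ann}, and the claim follows.

Consequently $J'=(I+\lie{m}_\psi\univ{g})\cap\mathcal U(\lie g_\psi)$. The ideal $J'$ is the intersection of the finitely many $\mathbf S$-conjugates of one prime ideal. These are its minimal primes, and $J$ is the intersection of some of them. This gives the finiteness, and the `only if' part follows from $(*)$.
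\end{proof}

\section{General theory}

We first study holonomic measures and define holonomic representations. We then control their spectral measures, first for reductive groups and then in general.

\subsection{Holonomic measure}

For a real polynomial $p$, let $p_+^s$ be $p^s$ on $\{p>0\}$ and zero elsewhere.

\begin{lemma}\label{lem:limit}
Let $\mu$ be a holonomic complex Radon measure on $\RR^n$, $p\in k[x]$, $\alpha\in\kb$ and $j\in\{0,1\}$. Suppose that $p_+^{\alpha+s}$ is locally $\mu$-integrable for $s>0$, and that $s^jp_+^{\alpha+s}\mu$ converges to a distribution $u$ as $s\downarrow0$. Then $u$ is holonomic.
\end{lemma}

\begin{proof}
We may assume $p\neq0$. Put $\xi=\mu\otimes p^{\alpha+s}\in(\D\mu)[p^{-1},s]p^{\alpha+s}$ and $M=\D[s]\xi$. The $\kb[s]$-module $\D_{\leq m}[s]\xi$ is finitely generated and torsion-free, hence free. Its rank is $O(m^n)$ by Fact \ref{fact:D}. Therefore $M/sM$ is holonomic.

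Suppose $P(s)\xi=0$. For large $N$, $p^{N-\alpha-s}P(s)p^{\alpha+s}$ is an operator with polynomial coefficients that kills $\mu$. By the Leibniz rule, $P(s)(p_+^{\alpha+s}\mu)=0$ for large $\Re s$, and hence for $\Re s>0$ by analytic continuation. In the limit we obtain $P(0)u=0$. Thus $\D u$ is a quotient of $M/sM$.
\end{proof}

We record two special cases.
\begin{itemize}
\item[(a)] If $\mu$ is holonomic and $B$ is definable, then $1_B\mu$ is holonomic. Indeed, take $\alpha=j=0$ and use Boolean combinations.
\item[(b)] Let $\nu_y\,dy$ be a holonomic measure on $\RR^n\times\RR^d$. Suppose that the measures $\nu_y$ are locally uniformly bounded and converge weakly to $\nu_0$ as $y\to0$. Then $\nu_0$ is holonomic. Indeed, $s\|y\|^{2s-d}\nu_y\,dy$ converges to a non-zero multiple of $\nu_0\otimes\delta_0$.
\end{itemize}

\begin{lemma}\label{lem:push}
Let $\mu$ be a finite holonomic measure on $\RR^n$.
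\begin{enumerate}
\item The image of $\mu$ under a definable map is holonomic.
\item Let $g$ be a complex-valued definable function. Each of $g\mu$, $e^g\mu$ and $g^\alpha\mu$ ($g>0$, $\alpha\in\kb$) is holonomic whenever it is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform of $\mu$ is bounded and continuous. By (b), its restriction to a coordinate subspace is holonomic. This proves 1 for coordinate projections.

Next we lift $\mu$ to the graph of a definable function $g\colon\RR^n\to\RR$. There is a finite definable partition of $\RR^n$ such that, on each part, some $P\in k[x,t]$ satisfies $P(x,g(x))=0\neq\partial_tP(x,g(x))$. By (a), we may treat the parts separately. The closed subvariety
\[
\mathbf Z=\{(x,t,w):P=0,\ w\,\partial_tP=1\}
\]
is \'etale over the $x$-space. The pull-back of $\mu$ to $\mathbf Z(\RR)$ is a finite measure on $\RR^{n+2}$, and it is holonomic by Fact \ref{fact:D}. We cut it down to $\{t=g(x)\}$ and forget $w$. This shows that the lift is holonomic.

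Lifting repeatedly and projecting, we obtain 1. For 2, lift $\mu$ to the graph of $(\Re g,\Im g)$, on which $g$ is a linear function. Apply Fact \ref{fact:D} or Lemma \ref{lem:limit} there, and project.
\end{proof}

In particular, a finite measure with definable density on a definable manifold is holonomic.

\begin{lemma}\label{lem:disint}\leavevmode
\begin{enumerate}
\item A finite holonomic measure on $\RR^n$ is a finite sum $\sum_j\varphi_{j*}(f_j\,dx)$. Here the $\varphi_j$ are definable injections from open subsets of $\RR^{d_j}$ with disjoint images, and the $f_j$ are analytic.
\item Let $\mu=\int_{\RR^d}\delta_x\otimes\mu_x\,dx$ be a finite holonomic measure on $\RR^d\times\RR^n$. Then $\mu_x$ is holonomic over $\kx$ for almost all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact \ref{fact:D}, a holonomic measure has an analytic density outside a definable hypersurface. The hypersurface is a finite disjoint union of definable sets, each projecting injectively to a coordinate hyperplane. Hence 1 follows from (a) and Lemma \ref{lem:push} by induction on $n$.

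For 2, let $\D'$ be the Weyl algebra of $\RR^n$, and $r_m$ the rank of the $\kb[x]$-module generated by $\D'_{\leq m}\mu$. Multiplying $r_m$ independent elements of $\D'_{\leq m}\mu$ by the monomials in $x$ of degree at most $m$, we obtain
\[
r_m\binom{m+d}{d}\leq\dim\D_{\leq2m}\mu=O(m^{d+n}).
\]
Thus $r_m=O(m^n)$. There are countably many $P\in\kb[x]\otimes\D'$ with $P\mu=0$, and each satisfies $P(x)\mu_x=0$ for almost all $x$. Almost every $x$ also has algebraically independent coordinates. For such $x$, the span of $\D'_{\leq m}\mu_x$ over $\kb(x)$ has dimension at most $r_m$.
\end{proof}

\begin{definition}
Let $f$ be a Borel function on a definable set $X$, bounded by a definable function. We call $f$ a \textit{holonomic function} if $(f\circ\varphi)\mu$ is holonomic whenever $\varphi\colon\RR^n\to X$ is definable, $\mu$ is a finite holonomic measure and $(f\circ\varphi)\mu$ is finite.
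\end{definition}

\begin{lemma}\label{lem:function}\leavevmode
\begin{enumerate}
\item Holonomic functions form an algebra stable under definable pull-backs. For definable $g$, it contains $g$, $g^\alpha$ ($g>0$, $\alpha\in\kb$) and $e^g$ ($\Re g\leq0$).
\item Let $f(x,y)$ be a holonomic function and $\nu$ a finite holonomic measure. If $\int|f(x,y)|\,d|\nu|(y)$ is bounded by a definable function, then $\int f(x,y)\,d\nu(y)$ is a holonomic function.
\item Let $f$ be a bounded continuous function on a definable manifold. If $f\lambda$ is holonomic for one finite measure $\lambda$ with positive definable density, then $f$ is a holonomic function.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:push}, we may divide by positive definable functions without affecting holonomicity. For bounded functions, 1 is clear from the definition and the same lemma. For 2, multiply $\mu\otimes\nu$ by $f$ divided by the bound, and project.

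For 3, a finite definable atlas reduces us to an open set $V\subset\RR^d$. Extend $f$ by zero. Then $f(1+\|x\|^2)^{-d}dx$ is holonomic by Lemma \ref{lem:push}, and so is $f\,dx$. Given $\varphi$ and $\mu$, let $\mu'(x,z)$ be the lift of $\mu$ to the graph $x=\varphi(z)$. The measure $f(x+y)\mu'\,dy$ is obtained from an external product by a linear change of variables. Now let $y\to0$, apply (b) and forget $x$.
\end{proof}

\subsection{Holonomic representation}

\begin{definition}\label{def:holrep}
Let $\rho$ be a unitary representation of a group $G$ over $k$. A vector $v$ is \textit{holonomic} if $c_v$ is a holonomic function. We call $\rho$ \textit{holonomic} if the holonomic vectors span a dense subspace.
\end{definition}

If $v$ is holonomic and $\nu$ is a finite holonomic measure on $G$, then $\rho(\nu)v$ is holonomic. This follows from Lemma \ref{lem:function}, since
\[
c_{\rho(\nu)v}(g)=\iint c_v(y^{-1}gx)\,d\nu(x)\,d\overline\nu(y).
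\]

\begin{proposition}\label{prop:operations}
Holonomic representations are preserved by pull-backs along definable homomorphisms, tensor products, and induction from definable subgroups. The representation $L^2(X)$ is holonomic for any definable $G$-manifold $X$.
\end{proposition}

\begin{proof}
The first two operations are covered by Lemma \ref{lem:function}, since $c_{v\otimes w}=c_vc_w$.

Fix a finite measure $dx$ with positive definable density on $X$, and let $J(g,x)$ be the Jacobian of the action. Let $\sigma$ be a holonomic representation of a group $G'$ and $h\colon G\times X\to G'$ a definable cocycle. These define a representation of $G$ on $L^2(X)\otimes\sigma$. For a definable set $B$ and a holonomic vector $v$, the matrix coefficient of $1_B\otimes v$ is
\[
\int_X1_B(x)1_B(gx)J(g,x)^{1/2}c_v(h(g,x))\,dx.
\]
The integral of the absolute value is bounded by the Cauchy--Schwarz inequality. Hence $1_B\otimes v$ is holonomic by Lemma \ref{lem:function}. Trivial $\sigma$ gives $L^2(X)$. A definable section of $G\to G/G'$ gives the induced representation.
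\end{proof}

\subsection{Laplace transform}

Let $\bT$ be a torus with character lattice $\ZZ^r\subset E=\RR^r$. The algebra $\D(\bT)=\kb[e^{\pm t_j},\partial_{t_j}]$ acts on distributions on $E^*$. Fix a rational inner product $(\cdot,\cdot)$ on $E$, extended bilinearly to $E_\CC$, and a finite orthogonal group $W'$. In this subsection, $\mu$ is a finite positive measure on
\[
\{s\in E_\CC:\overline s\in W's,\ \|\Re s\|\leq C\},
\]
and we assume that $u(t)=\int e^{s(t)}d\mu(s)$ generates a holonomic $\D(\bT)$-module.

By a \textit{flat} we mean a non-empty subset $L\subset E_\CC$ defined by equations $\sum_j n_js_j=\alpha$ with $n_j\in\ZZ$ and $\alpha\in\kb$. Let $c_L$ be the point of $\Re L$ nearest to $0$, and set $L^u=L\cap(c_L+\sqrt{-1}E)$. Note that $(c_L,s)$ is constant on $L$.

For a coordinate orthant $O\subset E^*$, put $m_O(s)=\int_Ou(t)e^{-s(t)}dt$. The linearity of the poles in the next lemma is a phenomenon known from \cite{Sa}. It is also a case of the affinity in \cite{Ki}.

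\begin{lemma}\label{lem:poles}
The function $m_O$ extends meromorphically to $E_\CC$. On the tube over any ball in $E$, it has the form $g/\prod_j\ell_j$. Here $g$ is holomorphic of polynomial growth, and the $\ell_j$ are affine functions defining flats.
\end{lemma}

\begin{proof}
We may assume $O=\{t_j>0\}$. Write $m=m_O$. It is holomorphic and bounded when all $\Re s_j$ are large. By (a) and Kashiwara's equivalence, $1_Ou$ is holonomic. The Laplace transform takes $\partial_{t_j}$ to $s_j$ and exponentials to shifts. Hence the functions $p(s)m(s+a)$, with $p\in\kb[s]$, $a\in\ZZ^r$ and $\deg p,\|a\|\leq N$, span a space of dimension $O(N^r)$ over $\kb$.

Let $n\in\ZZ^r_{>0}$. By this estimate, the functions $m(s+jn)$ ($j\geq0$) are linearly dependent over $\kb[s]$. After a shift, we obtain a finite relation
\[
b_n(s)m(s)=\sum_{j\geq1}p_j(s)m(s+jn),\qquad b_n\neq0.
\]
It gives the continuation, with poles in $\bigcup_{j\geq0}(\{b_n=0\}-jn)$. It also shows that, on each tube, a polynomial multiple of $m$ is holomorphic of polynomial growth.

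Let $Z=\{f=0\}$ be a polar hypersurface with $f\in\kb[s]$ irreducible, and $S\subset\ZZ^r$ its stabilizer under translation. Assume that $\ZZ^r/S$ has rank at least two. For each $n$, the polar translates of $Z$ lie on finitely many rays in $\ZZ^r/S$ of direction $-n$. Taking two independent directions, we see that only finitely many translates are polar. Hence some polynomial multiple $m'$ of $m$ has a simple pole along $Z$ and no pole along the other translates. Let $a$ run over representatives of $\ZZ^r/S$. A sum $\sum_ap_a(s)m'(s+a)$ can vanish only if $f(s+a)$ divides $p_a$ for all $a$. This gives growth at least of order $N^{r-1}\cdot N^2$, a contradiction.

Thus $S$ has rank $r-1$, and $Z$ is a flat. The superfluous factors of the polynomial can be divided out. By Malgrange's division inequality, this preserves polynomial growth on a slightly smaller tube.
\end{proof}

\begin{lemma}\label{lem:residue}
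There are a finite set $\mathcal C\subset E$ and tempered distributions $T_c$ on $c+\sqrt{-1}E$ such that
\begin{align}
\int\widehat\phi\,d\mu=\sum_{c\in\mathcal C}\langle T_c,\widehat\phi\rangle\qquad(\phi\in C_c^\infty(E^*)). \label{eqn:residue}
\end{align}
Each $T_c$ is a finite sum of distributions of the form
\begin{align}
\Psi\mapsto\lim_{\eta\downarrow0}\int_{L^u}\frac{h(s)\,\partial^\beta\Psi(s)}{\prod_j\ell_j(s+\eta\epsilon)}\,ds. \label{eqn:term}
\end{align}
Here $L$ is a flat with $c_L=c$, $h$ is holomorphic of polynomial growth in a tube, the $\ell_j$ define flats and are non-constant on $L$, and $\epsilon$ is a generic real direction in $L$.
\end{lemma}

\begin{proof}
By Fourier inversion, $\int\widehat\phi\,d\mu=\int u\phi\,dt$ is, up to a constant, the sum over $O$ of the integrals of $m_O\widehat\phi$ over contours $\sigma_O+\sqrt{-1}E$. Apply Lemma \ref{lem:poles} to a ball centered at $0$ containing all the $\sigma_O$, chosen generically.

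We now argue as in \cite[Lemma 3.1]{HeOp}. Consider an integral of $h\,\partial^\beta\widehat\phi/\prod\ell_j$ over $L\cap\{\Re s=\sigma\}$, where no $\Re\ell_j$ vanishes at $\sigma$. Move $\sigma$ to $c_L+\eta\epsilon$, with $\eta>0$ small, along a generic path in the intersection of $\Re L$ with the ball. The final integral is independent of small $\eta$ and has the form \eqref{eqn:term}. The path crosses the real hyperplanes $\Re\ell_j=0$ one at a time. Each crossing contributes residues, which are finite sums of integrals of the same kind over smaller flats. Induction on $\dim L$ finishes the proof.
\end{proof}

The identity \eqref{eqn:residue} holds only for holomorphic test functions, which do not separate measures on $E_\CC$. Positivity allows us to identify its terms.

\begin{proposition}\label{prop:Laplace}
The measure $\mu$ is absolutely continuous with respect to the sum of the Lebesgue measures on finitely many sets $\lambda+\sqrt{-1}\lie{b}$, where $\lambda\in\kb^r$ and $\lie{b}\subset E$ is a rational subspace.
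\end{proposition}

\begin{proof}
Put $F_t(s)=\sum_{w\in W'}e^{(ws)(t)}$. The functions $F_t$ and $(s,s)$ are real on the support of $\mu$. So is $\widehat\phi$ if $\phi$ is real and $W'$-invariant. In particular, $(\Re s,\Im s)=0$ on the support.

We shall show $\mu=\sum_cT_c$ by induction on $|\mathcal C|$, using only \eqref{eqn:residue}, \eqref{eqn:term} and positivity. If $\mathcal C$ is empty, then $\int\widehat\phi^2d\mu=0$ for all real invariant $\phi$, so $\mu=0$. Otherwise, take $c\in\mathcal C$ of maximal norm $\varrho$.

For real invariant $\phi$, the identity \eqref{eqn:residue} gives
\[
\int F_t^2\,\widehat\phi^2\,d\mu\leq C'(1+\|t\|)^Ne^{2\varrho\|t\|}.
\]
Let $\varrho'>\varrho$. By Tonelli's theorem, $F_t(s)e^{-\varrho'\|t\|}$ is square integrable in $t$ for $\mu$-almost all $s$ with $\widehat\phi(s)\neq0$. The function $e^{s(t)}$ is a linear combination of translates of $t\mapsto F_t(s)$, so it has the same property. This forces $\|\Re s\|\leq\varrho'$. Letting $\phi$ run over an approximate identity, we obtain $\|\Re s\|\leq\varrho$ almost everywhere.

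Now let $\phi$ be arbitrary. Apply \eqref{eqn:residue} to $e^{y((c,s)-\varrho^2)}\widehat\phi(s)$ and let $y\to+\infty$. The left side converges to the integral of $\widehat\phi$ over $c+\sqrt{-1}E$, by dominated convergence. The terms with $c'\neq c$ tend to zero. Since $(c,s)$ is constant on each $L^u$ in \eqref{eqn:term}, the remaining term is a finite sum $\sum_b q_b(y)e^{\sqrt{-1}by}$ with real $b$ and polynomials $q_b$. Such a sum converges only if it is constant. Its value at $y=0$ is $\langle T_c,\widehat\phi\rangle$. The functions $\widehat\phi$ are dense in the Schwartz space of $c+\sqrt{-1}E$, so $T_c$ is the restriction of $\mu$ to this set. We subtract it and apply the induction hypothesis.

It remains to examine the positive measure $T_c$. Take the sets $L^u$ and the zero sets of the $\ell_j$ on them, and close this family under intersection. We obtain a finite family $\mathcal L$ of sets of the form $\lambda+\sqrt{-1}\lie{b}$, whose union supports $T_c$. Let $F\in\mathcal L$, and consider a point of $F$ lying on no smaller member. Choose affine coordinates $(y',y'')$ with $F=\{y''=0\}$. Every member of $\mathcal L$ through the point contains $F$. Hence, near the point, $T_c$ is a sum of derivatives of products of a smooth function and a distribution in $y''$ alone. For a cut-off function $\chi\geq0$, the image of $\chi T_c$ in the $y'$-space is therefore smooth. This image dominates the restriction of $\chi T_c$ to $F$, which is thus absolutely continuous.
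\end{proof}

\subsection{Reductive case}

We use the notation of Subsection \ref{sub:inf}. Let $\varpi$ be the product of the positive coroots.

Let $u$ be a distribution on $G$ which is $K$-finite on both sides. For $\phi\in C_c^\infty(\lie{h}_c)$, define $\gamma\in C_c^\infty(\lie{h}_c)^W$ and a number $a_u(\phi)$ by
\[
\widehat\gamma(\Lambda)=\frac{\sum_{w\in W}\sgn(w)\widehat\phi(w\Lambda)}{\varpi(\Lambda)},\qquad a_u(\phi)=\langle u,f_{\gamma,\Gamma}\rangle.
\]
By Fact \ref{fact:Arthur}, this is independent of sufficiently large $\Gamma$. If $u$ is a $K$-finite matrix coefficient of a subquotient of a principal series with infinitesimal character $\Lambda$, then
\begin{align}
a_u(\phi)=\widehat\gamma(\Lambda)u(1). \label{eqn:a}
\end{align}
We let $\D(\bT)$ act on the linear functionals $a_u$ by transposition. We identify $\Zg$ with $S(\lie{h})^W$, and write $\ad(X)$ for the vector field of conjugation by $X\in\lie{g}$.

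\begin{lemma}\label{lem:radial}
For $X\in\lie{g}$, $z\in\Zg$ and a regular class function $\chi$ on $\bG$, we have
\[
a_{\ad(X)u}=0,\qquad a_{zu}=z(\partial)a_u,\qquad a_{\chi u}=\chi|_{\bT}\,a_u.
\]
\end{lemma}

\begin{proof}
Fix $\phi$ and the $K$-types of $u$. Then each side is the pairing of $u$ with a $K$-finite test function. By Fact \ref{fact:Arthur} and continuity, we may assume that $u$ is a matrix coefficient of a principal series $\pi$ with generic continuous parameter. The first two identities follow from \eqref{eqn:a}.

For the third, let $\chi$ be the character of a finite-dimensional module $F$. Then $\chi u$ is a matrix coefficient of $F\otimes\pi$. This representation is a direct sum of principal series, since the Casimir element separates the steps of its standard filtration for generic parameters. Hence $a_{\chi u}(\phi)=(z(\chi u))(1)$ for any $z\in\Zg$ agreeing with $\widehat\gamma$ on a sufficiently large finite set. The right side is $z'(\Lambda)u(1)$, where $z'\in\Zg$ is the partial trace over $F$ of the coproduct of $z$. We have
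\[
\varpi(\Lambda)z'(\Lambda)=\sum_\nu\varpi(\Lambda+\nu)z(\Lambda+\nu),
\]
where $\nu$ runs over the weights of $F$ with multiplicity (cf.\ \cite{Kos}). Indeed, for very dominant integral $\Lambda$ this follows from Weyl's dimension formula, and both sides are polynomials. Since $\varpi(\Lambda)\neq0$ generically and $\widehat{\chi\phi}(s)=\sum_\nu\widehat\phi(s+\nu)$, we obtain $a_{\chi u}(\phi)=a_u(\chi\phi)$.
\end{proof}

\begin{lemma}\label{lem:radialhol}
If $v$ is a $K$-finite holonomic vector, then $\D(\bT)a_{c_v}$ is holonomic.
\end{lemma}

\begin{proof}
First, $M=\D(\bG)c_v$ is holonomic. To see this, triangulate the image of $G$ in $\bG(\RR)$. This partitions $G$ into finitely many definable sets $B$ whose closures inject into $\bG(\RR)$. Embed $\bG$ as a closed subvariety of an affine space. The image of $1_Bc_v\,dg$ is a polynomial multiple of a finite holonomic measure. Hence $\D(\bG)(1_Bc_v)$ is holonomic by Kashiwara's equivalence.

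Regard $\D(\bT)\otimes\D(\bG)$ as a left module over the first factor and a right module over the second. Let $Q$ be its quotient by the submodule generated by the $\kb$-rational elements
\[
1\otimes\ad(X),\qquad z(\partial)\otimes1-1\otimes z,\qquad \chi|_\bT\otimes1-1\otimes\chi.
\]
The characteristic variety of $Q$ maps with finite fibers to
\[
\{(g,\xi)\in\bG\times\lie{g}^*:\Ad^*(g)\xi=\xi\}.
\]
This variety has dimension $\dim\bG$ over each coadjoint orbit, and each fiber of $\lie{g}^*\to\lie{h}^*/W$ contains finitely many orbits. Its dimension is thus at most $\dim\bG+\dim\bT$, so $Q$ is holonomic. By Fact \ref{fact:D}, $Q\otimes_{\D(\bG)}M$ is a holonomic $\D(\bT)$-module.

All elements of $M$ are $K$-finite. By Lemma \ref{lem:radial}, the rule $P\otimes D\otimes u\mapsto Pa_{Du}$ defines a $\D(\bT)$-homomorphism on $Q\otimes_{\D(\bG)}M$. Its image contains $a_{c_v}$.
\end{proof}

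\begin{theorem}\label{thm:reductive}
Let $v$ be a holonomic vector of a unitary representation of a connected reductive group over $k$. The image of $\mu_v$ in $\lie{h}^*/W$ is absolutely continuous with respect to the images of the Lebesgue measures on countably many sets $\lambda+\sqrt{-1}\lie{b}$. Here $\lambda$ is $\kb$-rational and $\lie{b}\subset E$ is a rational subspace. Finitely many sets suffice if $v$ is $K$-finite.
\end{theorem}

\begin{proof}
Suppose that $v$ is $K$-finite. By \eqref{eqn:a} and the subquotient theorem, $\varpi(\partial)a_{c_v}$ is the function
\[
t\mapsto\int_{\widehat G}\sum_{w\in W}e^{(w\Lambda_\tau)(t)}d\mu_v(\tau).
\]
It is holonomic by Lemma \ref{lem:radialhol}. Let $W'$ be generated by $W$ and $\theta$, and choose a $W'$-invariant rational inner product on $E$. By Fact \ref{fact:inf}, Proposition \ref{prop:Laplace} applies to the measure $\int\sum_w\delta_{w\Lambda_\tau}d\mu_v$.

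In general, $v$ is a limit of vectors $\rho(p\,dk)v$, where $p$ is a polynomial over $k$ in a faithful definable representation of $K$. These vectors are $K$-finite and holonomic.
\end{proof}

\subsection{General case}

Let $G$ be a non-reductive group over $k$, and let $A$ be as in Subsection \ref{sub:Mackey}. Let $\rho$ be a unitary representation and $\mathcal E$ the projection-valued measure of $\rho|_A$. We call a vector \textit{regularized} if it has the form $\rho(1_B\,dg)v'$, where $v'$ is holonomic and $B$ is definable and relatively compact. Regularized vectors are holonomic, and they approximate every holonomic vector.

Let $v$ be regularized, and put $\nu=\langle\mathcal E(\cdot)v,v\rangle$. Decompose $\rho$ over the orbits by Fact \ref{fact:Mackey}, and write the component over $G\psi$ as $\Ind\sigma_\psi$. Because of the convolution, the component of $v$ is a continuous function on $G$. Its value at $1$ is non-zero for $\nu$-almost all $\psi$. Let $F_\psi$ be this function, normalized by $\|F_\psi(1)\|=1$. For a Borel set $\N\subset\widehat G$, let $\N_\psi$ be the set of irreducible $\psi$-representations $\sigma$ with $\Ind\sigma\in\N$. The construction of induced representations gives
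\begin{align}
c_v(g\exp X)&=\int e^{\sqrt{-1}\psi(X)}\langle F_\psi(1),F_\psi(g)\rangle\,d\nu(\psi)\qquad(X\in\lie{a}_\RR), \label{eqn:fiber}\\
\mu_v(\N)&=\int\mu_{F_\psi(1)}(\N_\psi)\,d\nu(\psi). \label{eqn:fibermeasure}
\end{align}

\begin{lemma}\label{lem:stabilizer}
The measure $\nu$ is a finite sum $\sum_j\varphi_{j*}(f_j\,dx)$ with definable $\varphi_j$. For almost all $x$ with $f_j(x)\neq0$ and $\psi=\varphi_j(x)$, the vector $F_\psi(1)$ of $\sigma_\psi$ is holonomic over $\kx$.
\end{lemma}

\begin{proof}
The Fourier transform of $\nu$ is the restriction of $c_v$ to $A$. Hence $\nu$ is holonomic, and the first assertion follows from Lemma \ref{lem:disint}.

Put $C_\psi(g)=\langle F_\psi(1),F_\psi(g)\rangle$. Fix a finite measure $\lambda$ with positive definable density on $G$. The measure $c_v(g\exp X)\,d\lambda(g)\,dX$ is tempered and holonomic. By \eqref{eqn:fiber}, its Fourier transform in $X$ is $C_\psi(g)\,d\lambda(g)\,d\nu(\psi)$. This measure is finite, since $\int|C_\psi(g)|\,d\nu\leq\|v\|^2$. Cut it down to the image of $\varphi_j$, transport it by $\varphi_j^{-1}$, and apply Lemma \ref{lem:disint}. We find that $C_\psi\lambda$ is holonomic over $\kx$ for almost all $x$ with $f_j(x)\neq0$.

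Fix such an $x$, and work over $\kx$. Choose a small definable submanifold $S\ni1$, relatively compact in $G$, such that multiplication $S\times G_\psi\to G$ is an open embedding. On $S\times G_\psi$, the function
\[
\delta(h)^{1/2}C_\psi(sh)=\langle\sigma_\psi(h)F_\psi(1),F_\psi(s)\rangle
\]
is bounded and continuous. By Lemmas \ref{lem:push} and \ref{lem:function}, it is a holonomic function. Its restriction to $s=1$ is the matrix coefficient of $F_\psi(1)$.
\end{proof}

We now formulate absolute continuity in a way suited to induction. In the next definition, `for almost all $x\in\RR^d$' is understood in the iterated sense: for almost all $x_1$, for almost all $x_2$, and so on. For a measurable condition, this is the usual meaning by Fubini's theorem.

\begin{definition}
Let $G$ be a group over $k$. A Borel set $\N\subset\widehat G$ is \textit{$k$-negligible} if, for every $d\geq0$, it is disjoint from $\widehat G(\kx)$ for almost all $x\in\RR^d$.
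\end{definition}

By definition, a $k$-negligible set is $\kx$-negligible for almost all $x$.

\begin{theorem}\label{thm:negligible}
Let $v$ be a holonomic vector of a unitary representation of a group $G$ over $k$. Then $\mu_v(\N)=0$ for every $k$-negligible set $\N$.
\end{theorem}

\begin{proof}
Suppose first that $G$ is reductive. Let $\N'\subset\lie{h}^*$ be the set of infinitesimal characters of the constituents of $\tau|_{G_0}$ for $\tau\in\N$. It is a Suslin set, hence measurable. Parametrize a set $\lambda+\sqrt{-1}\lie{b}$ of Theorem \ref{thm:reductive} by $x\in\RR^d$, using a rational basis of $\lie{b}$. If the point with parameter $x$ is an infinitesimal character of $\tau|_{G_0}$, then $\tau\in\widehat G(\kx)$ by Fact \ref{fact:inf} and $(*)$. Hence $\N'$ meets $\lambda+\sqrt{-1}\lie{b}$ in a null set. The $G_0$-spectrum of $P_\N v$ lies over $\N'$, so Theorem \ref{thm:reductive} gives $P_\N v=0$.

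In general, we use induction on $\dim G$, for all fields $k$ simultaneously. We may assume that $G$ is not reductive and $v$ is regularized. Take $\psi=\varphi_j(x)$ as in Lemma \ref{lem:stabilizer}, and put $k'=\kx$ and $w=F_\psi(1)$. For almost all $x$, the vector $w$ is holonomic over $k'$ and $\N$ is $k'$-negligible. Then $\N_\psi$ is $k'$-negligible by Lemma \ref{lem:ann}. By \eqref{eqn:fibermeasure}, it suffices to show $\mu_w(\N_\psi)=0$.

If $\psi$ is not exceptional, then $\sigma_\psi$ factors through a group of smaller dimension. A definable section of the quotient map shows that $w$ is holonomic for that group. The induction hypothesis applies.

If $\psi$ is exceptional, write $\sigma_\psi=\sigma_1\otimes\omega$ by Fact \ref{fact:Weil}. Then $\N_\psi$ corresponds to a $k'$-negligible subset $\N_1$ of the dual of $\widetilde R$. For a $k'$-point $u$ of $U$, let $w_u\otimes e$ be the projection of $\sigma_\psi(u)w$ along the vacuum. The projection is given by a Gaussian measure, so $w_u\otimes e$ is holonomic. Its matrix coefficient on $\widetilde R$ is $j(r)c_{w_u}(r)$. Hence $w_u$ is holonomic, and $P_{\N_1}w_u=0$ by the reductive case. The vectors $\omega(u)^{-1}e$ span a dense subspace of $\omega$. Therefore $(P_{\N_1}\otimes1)w=0$, as desired.
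\end{proof}

\section{Branching problem}

It remains to show that irreducible representations are holonomic, and to convert Theorem \ref{thm:negligible} into a direct integral decomposition.

\subsection{Irreducible representation}

\begin{theorem}\label{thm:irreducible}
Let $G$ be a group over $k$ and $\tau\in\widehat G(k)$. Then $\tau$ is holonomic over $k$, and only finitely many elements of $\widehat G$ have the annihilator $\Ann(\tau)$.
\end{theorem}

\begin{proof}
Suppose that $G$ is reductive. The ideal $\Ann(\tau)\cap\Zg$ has finite codimension and is defined over $\kb$. Hence the infinitesimal characters of $\tau|_{G_0}$ are $\kb$-rational. The finiteness follows from Fact \ref{fact:inf} and Frobenius reciprocity.

Let $K$ be a definable maximal compact subgroup of $G$, and write $g=\kappa(g)e^{H(g)}n(g)$ for the Iwasawa decomposition of $G_0$. By the subquotient theorem, the $K$-finite matrix coefficients of $\tau$ on $G_0$ are finite sums of integrals
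\[
\int_{K_0}e^{\lambda(H(g^{-1}y))}p_1(\kappa(g^{-1}y))\,p_2(y)\,dy.
\]
Here $\lambda$ is $\kb$-rational and $p_1,p_2$ are matrix coefficients of $K_0$. The first factor is a product of powers of positive definable functions with exponents in $\kb$. The $p_i$ are linear combinations of definable functions. Thus the integrals are holonomic by Lemma \ref{lem:function}. The other components of $G$ are treated by translation by $k$-points of $K$.

Suppose that $G$ is not reductive. We use induction on $\dim G$. By Fact \ref{fact:Mackey}, we have $\tau=\Ind\sigma$ for an irreducible $\psi$-representation $\sigma$. The ideal $\Ann(\tau)\cap\univ{a}$ defines the closure of the complex orbit of $\sqrt{-1}\psi$. Hence this orbit is determined by $\Ann(\tau)$ and is defined over $\kb$. Its intersection with $\sqrt{-1}\lie{a}_\RR^*$ is a definable set in which every $G$-orbit is open. So there are finitely many possibilities for $G\psi$, and we may take $\psi$ to be $k$-rational.

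By Lemma \ref{lem:ann}, there are finitely many possibilities for $\Ann(\sigma)$, all defined over $\kb$. If $\psi$ is not exceptional, the induction hypothesis applies to $\sigma$. Otherwise $\sigma=\sigma_1\otimes\omega$. By Fact \ref{fact:Weil}, the reductive case applies to $\sigma_1$, and the vacuum and its translates by $k$-points are holonomic. In both cases, $\sigma$ is holonomic and belongs to a finite set determined by $\Ann(\tau)$. Proposition \ref{prop:operations} shows that $\tau$ is holonomic.
\end{proof}

Every ideal of $\univ{g}$ is defined over some countable field. Hence the theorem applies to every $\tau\in\widehat G$ after enlarging $k$.

\subsection{Irreducible decomposition}\label{sub:decomp}

\begin{theorem}\label{thm:tame}
Every holonomic representation $\rho$ of a group $G$ over $k$ is tame, with definable maps $\varphi_j$.
\end{theorem}

\begin{proof}
In \eqref{eqn:decomp} we may take $\mu=\sum_i2^{-i}\mu_{v_i}$, where the $v_i$ are holonomic unit vectors spanning a dense subspace. By Theorem \ref{thm:negligible}, $\mu$ vanishes on $k$-negligible sets.

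Let $\mathcal G$ be the disjoint union of the Grassmannians of the spaces $\mathcal U_n(\lie{g})$. We realize them as real algebraic sets of Hermitian projections, using $k$-rational bases. Define $\alpha\colon\widehat G\to\mathcal G$ by $\alpha(\tau)=\Ann(\tau)\cap\mathcal U_n(\lie{g})$, where $n$ is the least integer for which this subspace generates $\Ann(\tau)$. The condition $u\in\Ann(\tau)$ is closed in $(u,\tau)$, so $\alpha$ is Borel. It is finite-to-one by Theorem \ref{thm:irreducible}. For $k'\supset k$, we have $\tau\in\widehat G(k')$ if and only if $\alpha(\tau)$ has coordinates in $k'$.

Call $z\in(0,1)^d$ generic if its coordinates are algebraically independent over $k$. By cell decomposition, every point of $\mathcal G$ has the form $\varphi(z)$ for a definable injection $\varphi\colon(0,1)^d\to\mathcal G$ and a generic $z$. There are countably many such $\varphi$.

Fix $\varphi$, and let $Z\subset(0,1)^d$ be a Borel null set of generic points. We claim that $\alpha^{-1}(\varphi(Z))$ is $k$-negligible. Suppose that it meets $\widehat G(\kx)$ for a point $x$ with algebraically independent coordinates. Then $\eta(x)\in Z$ for a definable map $\eta$. Near $x$, this map is smooth and has constant rank. The rank is $d$, since otherwise $\eta(x)$ would lie in a definable set of smaller dimension. Preimages of null sets under submersions are null, and there are countably many $\eta$. This proves the claim.

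Hence $\alpha_*\mu$ is absolutely continuous with respect to $\varphi_*(dz)$ on the image of the generic points. By the Lusin--Novikov theorem, we can partition $\widehat G$ into countably many Borel sets, each mapped injectively by $\alpha$ into one such image. We identify each part with a Borel subset of a cube, and discard the set where the density of $\mu$ vanishes. This gives \eqref{eqn:tame}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{intro:main} and \ref{intro:holonomic}]
Choose $k$ over which the data are defined. The given irreducible representations are holonomic by Theorem \ref{thm:irreducible}. The four kinds of representations in Theorem \ref{intro:main} are holonomic by Proposition \ref{prop:operations}. They are tame by Theorem \ref{thm:tame}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:cor}]
In \eqref{eqn:tame} we have $\tau_{j,x}\in\widehat G(\kx)$. The case $d_j=0$ is the second assertion. A symmetric element of $\univ{g}^G$ acts on $\tau_{j,x}$ by a scalar in $\kx$. Hence, on each of countably many Borel parts of $\Sigma_j$, this scalar is a definable function of $x$. The image of the Lebesgue measure under a definable function is the sum of an atomic measure and an absolutely continuous one. This shows the first assertion.
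\end{proof}

\begin{remark}
Applying Theorem \ref{thm:tame} to an irreducible representation gives the converse of Theorem \ref{thm:irreducible}. Thus $\tau$ is holonomic over $k$ if and only if $\Ann(\tau)$ is defined over $\kb$.
\end{remark}

The following examples show the limits of Theorem \ref{intro:main}.

\begin{example}
Restrict a representation of positive mass of the Poincar\'e group to the translations. The spectrum is a mass hyperboloid. Hence the affine subspaces of Theorem \ref{thm:reductive} have to be replaced by curved families for non-reductive groups.
\end{example}

\begin{example}\label{ex:Mautner}
Let $\RR\ltimes\CC^2$ be the Mautner group. Here $t\in\RR$ acts by $(e^{\sqrt{-1}t},e^{\sqrt{-1}at})$ with $a$ irrational. The representation induced from the character $(1,1)$ of $\CC^2$ is irreducible. Its restriction to $\CC^2$ has as spectral measure the arc length on a dense line in a two-dimensional torus. This line meets every algebraic curve in a countable set, and it is null in every semialgebraic manifold of higher dimension. Hence the restriction is not tame.
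\end{example}

\begin{thebibliography}{99}\small

\bibitem{ACRS} A.~Aizenbud, R.~Cluckers, M.~Raibaut and T.~Servi. Analytic holonomicity of real $\mathcal C^{\mathrm{exp}}$-class distributions. arXiv:2403.20167.

\bibitem{Ar} J.~Arthur. A Paley--Wiener theorem for real reductive groups. \textit{Acta Math.} 150, 1983.

\bibitem{Ba} E.~M.~Baruch. A proof of Kirillov's conjecture. \textit{Ann. of Math.} 158, 2003.

\bibitem{Be} J.~Bernstein. The analytic continuation of generalized functions with respect to a parameter. \textit{Funct. Anal. Appl.} 6, 1972.

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy. \textit{Real algebraic geometry}. Springer, 1998.

\bibitem{CG} L.~Corwin and F.~P.~Greenleaf. Spectrum and multiplicities for restrictions of unitary representations in nilpotent Lie groups. \textit{Pacific J. Math.} 135, 1988.

\bibitem{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull. Plancherel theory for real spherical spaces: construction of the Bernstein morphisms. \textit{J. Amer. Math. Soc.} 34, 2021.

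\bibitem{Di} J.~Dixmier. Sur la repr\'esentation r\'eguli\`ere d'un groupe localement compact connexe. \textit{Ann. Sci. \'Ecole Norm. Sup.} 2, 1969.

\bibitem{Du77} M.~Duflo. Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple. \textit{Ann. of Math.} 105, 1977.

\bibitem{Du82} M.~Duflo. Th\'eorie de Mackey pour les groupes de Lie alg\'ebriques. \textit{Acta Math.} 149, 1982.

\bibitem{Fo} G.~B.~Folland. \textit{Harmonic analysis in phase space}. Princeton Univ. Press, 1989.

\bibitem{Fu} H.~Fujiwara. Sur les restrictions des repr\'esentations unitaires des groupes de Lie r\'esolubles exponentiels. \textit{Invent. Math.} 104, 1991.

\bibitem{GSS} D.~Gourevitch, S.~Sahi and E.~Sayag. Analytic continuation of equivariant distributions. arXiv:1608.03442.

\bibitem{HaOs} B.~Harris and Y.~Oshima. On the asymptotic support of Plancherel measures for homogeneous spaces. arXiv:2201.11293.

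\bibitem{HeOp} G.~J.~Heckman and E.~M.~Opdam. Yang's system of particles and Hecke algebras. \textit{Ann. of Math.} 145, 1997.

\bibitem{HoKa} R.~Hotta and M.~Kashiwara. The invariant holonomic system on a semisimple Lie algebra. \textit{Invent. Math.} 75, 1984.

\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki. \textit{$D$-modules, perverse sheaves, and representation theory}. Birkh\"auser, 2008.

\bibitem{Ki} M.~Kitagawa. Cartan subalgebras for restrictions of $\lie{g}$-modules. arXiv:2405.10382.

\bibitem{Ki26} M.~Kitagawa. Criteria for discrete decomposability and admissibility in the branching problem. arXiv:2609.06458.

\bibitem{Kn} A.~W.~Knapp. \textit{Representation theory of semisimple groups}. Princeton Univ. Press, 1986.

\bibitem{Ko} T.~Kobayashi. Discrete decomposability of the restriction of $A_{\lie q}(\lambda)$ with respect to reductive subgroups III. \textit{Invent. Math.} 131, 1998.

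\bibitem{Kos} B.~Kostant. On the tensor product of a finite and an infinite dimensional representation. \textit{J. Funct. Anal.} 20, 1975.

\bibitem{Li} W.-W.~Li. On the regularity of $D$-modules generated by relative characters. arXiv:1905.08135.

\bibitem{Ma} G.~W.~Mackey. Unitary representations of group extensions I. \textit{Acta Math.} 99, 1958.

\bibitem{Oa} T.~Oaku. Algorithms for integrals of holonomic functions over domains defined by polynomial inequalities. arXiv:1108.4853.

\bibitem{Sa} C.~Sabbah. Lieu des p\^oles d'un syst\`eme holonome d'\'equations aux diff\'erences finies. \textit{Bull. Soc. Math. France} 120, 1992.

\bibitem{Su} B.~Sun. Almost linear Nash groups. arXiv:1310.8011.

\end{thebibliography}

\end{document}
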